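# Best polynomial approximation on arbitrary convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the rate of best polynomial approximation in $L^p(K)$ by finite differences, for every convex body $K\subset\mathbb R^d$ and every $0<p\le\infty$. The modulus of smoothness is formed by rotating along ellipses inscribed in $K$. We prove direct and inverse theorems of every order, with no boundary regularity and with constants independent of $K$. We prove the same for a modulus formed from straight differences, and identify its $K$-functional.

## 1. Introduction

Let $\Pi_n$ denote the real polynomials in $d$ variables of total degree at most $n$. Put $E_n(f)_p=\inf_{P\in\Pi_n}\|f-P\|_{L^p(K)}$, where $L^\infty$ means $C(K)$. A basic problem is to find a modulus of smoothness on $K$ that satisfies both a Jackson inequality and the matching inverse inequality.

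### Previous results

The problem has been solved for the following domains.

- Intervals and simple polytopes (Ditzian–Totik [8]), and all convex polytopes (Totik [15]).
- The ball (Dai–Xu [6]).
- Smooth algebraic domains in the uniform norm, using differences along circles and segments (Totik [16]).
- $C^2$ domains (Dai–Prymak [4]), with the direct theorem for $0<p\le\infty$ and the inverse theorem for $p\ge1$. That paper notes that it is unclear how to extend Totik's circle theorem to $p<\infty$.
- The circular cone with special weights (Ge–Xu [10]), with the inverse theorem for orders $1$ and $2$.

In the plane, results were announced by Ivanov [11] for piecewise $C^2$ domains and by Netrusov [13] for convex domains. Dubiner [9] developed a general theory relating global to local polynomial approximation, and introduced the metric used below. Dai and Prymak [5] proved that this metric is doubling on every convex body, and constructed fast decreasing polynomials and optimal meshes.

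To my knowledge, matching direct and inverse theorems of all orders for a finite-difference modulus on arbitrary convex bodies in $\mathbb R^d$ were not known, even for $p=\infty$.

Our starting point is the idea of Ge and Xu. They measure smoothness by rotations whose increment adapts to the singularity, namely $h/\sqrt t$ at height $t$ above the apex, and pair this with localized polynomial kernels. That increment is the angular displacement along an ellipse lying on the cone (Remark 2.1). In this form the idea makes sense on every convex body.

### New results

Place the centroid of $K$ at $0$. For $x\in K$ and $v\in\mathbb R^d$ put
$$\gamma_{x,v}(\theta)=x\cos^2\tfrac\theta2+v\sin\theta,\qquad F_x=\{v:\gamma_{x,v}(\mathbb R)\subset K\}.$$
Thus $\gamma_{x,v}$ is a possibly degenerate ellipse that leaves $x$ with velocity $v$ and passes through the centroid. For $r\in\mathbb N$ and $0<t\le1/r$ define
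$$\Delta_h^rf(x,v)=\sum_{j=0}^r(-1)^j\binom rj f(\gamma_{x,v}(jh)),$$
$$\omega_r(f,t)_p=\sup_{0<h\le t}\Big(\int_K\frac1{|F_x|}\int_{F_x}|\Delta_h^rf(x,v)|^p\,dv\,dx\Big)^{1/p}.$$
For $p=\infty$, take the supremum over $x\in K$ and $v\in F_x$ instead of integrating. Write $\bar p=\min(p,1)$.

**Theorem 1.** Let $K\subset\mathbb R^d$ be any convex body, $0<p\le\infty$, $f\in L^p(K)$ and $n\ge r\ge1$. Then
$$E_n(f)_p\le C\,\omega_r(f,1/n)_p, \tag{J}$$
$$\omega_r(f,1/n)_p\le Cn^{-r}\Big(\sum_{k=0}^n(k+1)^{r\bar p-1}E_k(f)_p^{\bar p}\Big)^{1/\bar p}. \tag{I}$$
The constant $C$ depends only on $d,r,p$.

Hence, for $0<\alpha<r$, we have $E_n(f)_p=O(n^{-\alpha})$ if and only if $\omega_r(f,t)_p=O(t^\alpha)$.

Polynomials restrict to trigonometric polynomials on ellipses. So (J) and the classical periodic inverse theorem also give the following.

**Corollary.** Let $\alpha>0$ and $f\in C(K)$. Then $E_n(f)_\infty=O(n^{-\alpha})$ if and only if the functions $\theta\mapsto f(a_0+a_1\cos\theta+a_2\sin\theta)$, taken over all possibly degenerate ellipses in $K$, are bounded in the Hölder–Zygmund space of order $\alpha$.

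For the second modulus, let $\mathcal L$ be the set of affine functions with $\min_K\ell=0$ and $\max_K\ell=1$. We use Dubiner's metric in the affinely invariant form
$$\rho(x,y)=\max_{\ell\in\mathcal L}\big|\sqrt{\ell(x)}-\sqrt{\ell(y)}\big|\le1,\qquad B(x,t)=\{y\in K:\rho(x,y)\le t\}.$$
Following the form of Ivanov's averaged moduli, put
$$\delta^rf(x,y)=\sum_{j=0}^r(-1)^j\binom rjf\big(x+\tfrac jr(y-x)\big),$$
$$\tau_r(f,t)_p=\Big(\int_K\frac1{|B(x,t)|}\int_{B(x,t)}|\delta^rf(x,y)|^p\,dy\,dx\Big)^{1/p},$$
again with a supremum for $p=\infty$. Finally, let $\mathcal D^rg(x)=\max_{v\in F_x}|\partial_v^rg(x)|$. On $[-1,1]$ this equals $(1-|x|)^{r/2}|g^{(r)}(x)|$, which is equivalent to the Ditzian–Totik weighted derivative.

**Theorem 2.** Inequalities (J) and (I) also hold with $\tau_r$ in place of $\omega_r$. For $1\le p\le\infty$ and $0<t\le1/r$,
$$\tau_r(f,t)_p\asymp\inf_{g\in C^r(\mathbb R^d)}\big(\|f-g\|_p+t^r\|\mathcal D^rg\|_p\big).$$
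All constants depend only on $d,r,p$.

Part of the argument works with weights. A finite nonzero Borel measure $\mu$ on $K$ is *doubling* if $\mu(B(x,2t))\le L\mu(B(x,t))$ for all $x,t$. A set is *$t$-separated* if its points have mutual $\rho$-distances greater than $t$. A *$t$-net* is a maximal such set. Fix any $t$-net $X$ in $K$ and put
$$e_z=\min_{q\in\Pi_{r-1}}\|f-q\|_{L^p(B(z,4t),\mu)},\qquad \Omega_r(f,t)_{p,\mu}=\|(e_z)_{z\in X}\|_{\ell^p}.$$

**Theorem 3.** Let $\mu$ be doubling and $0<p\le\infty$. The following hold with constants depending only on $d,r,p,L$, and on $\varepsilon$ in (b).

(a) $\|\mathcal D^rP\|_{L^p(\mu)}\le Cn^r\|P\|_{L^p(\mu)}$ for $P\in\Pi_n$.

(b) Let $p<\infty$, $0<\varepsilon<1$ and $n\ge1$. There is a partition of $K$ into at most $Cn^d$ Borel sets $R_j$ such that, for all $x_j\in R_j$ and $P\in\Pi_n$,
$$\Big|\sum_j\mu(R_j)|P(x_j)|^p-\int|P|^pd\mu\Big|\le\varepsilon\int|P|^pd\mu .$$

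(c) Inequalities (J) and (I) hold in $L^p(\mu)$ with $\Omega_r$ in place of $\omega_r$.

For Lebesgue measure, an inequality of type (b) was proved in [3] on $C^\alpha$ domains with $\alpha>2-2/d$ and $p>d-1$. Part (c) is a local-to-global theorem of Dubiner's type, and I do not claim that principle as new.

The main new tools are a nonnegative localized polynomial partition of unity (Section 3) and a way of converting elliptic differences into straight ones (Section 7). Apart from textbook facts, the only result used without proof is the Whitney inequality of Dekel and Leviatan, stated in Section 6. Constants $c,C>0$ never depend on $K$, $f$, the degree or the scale.

## 2. Geometry

Write $\dot\ell$ for the linear part of $\ell$. We have $K=\{x:\ell(x)\ge0\ \text{for all }\ell\in\mathcal L\}$. Minkowski's inclusion $-K\subset dK$ gives
$$\ell(0)\ge\beta:=1/(d+1)\qquad(\ell\in\mathcal L).$$

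**Ellipses.** The function
$$\ell(\gamma_{x,v}(\theta))=\ell(x)\cos^2\tfrac\theta2+2\dot\ell(v)\cos\tfrac\theta2\sin\tfrac\theta2+\ell(0)\sin^2\tfrac\theta2$$
is a quadratic form in $(\cos\frac\theta2,\sin\frac\theta2)$. Hence
$$F_x=\{v:\dot\ell(v)^2\le\ell(0)\ell(x)\ \text{for all }\ell\in\mathcal L\}. \tag{2.1}$$
This set is compact, convex and symmetric. It has positive volume when $x$ is an interior point.

For $v\in F_x$, the square root of the quadratic form is a seminorm dominated by the Euclidean norm. Therefore
$$\rho(x,\gamma_{x,v}(\theta))\le|\theta|/2. \tag{2.2}$$

**Remark 2.1.** Consider the cone $\{(y,t):|y|\le t\le1\}$, and let $\xi\perp\eta$ be unit vectors. The ellipse
$$(t\xi,t)\cos^2\tfrac\theta2+(\sqrt t\,\eta,0)\sin\theta+(-\xi,1)\sin^2\tfrac\theta2$$
lies on the lateral surface. Its angular velocity about the axis at $\theta=0$ is $1/\sqrt t$, the factor found by Ge and Xu.

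**Balls.** Each $B(x,t)$ is the intersection of $K$ with a family of slabs, so it is compact and convex. Let $x_\lambda=(1-\lambda)x+\lambda y$ for $0\le\lambda\le1$. Convexity of $b\mapsto(\sqrt a-\sqrt b)^2$ gives $\rho(x,x_\lambda)\le\sqrt\lambda\,\rho(x,y)$. Applying this twice gives
$$\rho(x_\lambda,x_{\lambda'})\le|\lambda-\lambda'|^{1/2}\rho(x,y). \tag{2.3}$$
For $\Lambda\ge1$ we recover the doubling property of [5]:
$$B(x,\Lambda t)-x\subset\Lambda^2(B(x,t)-x),\qquad |B(x,\Lambda t)|\le\Lambda^{2d}|B(x,t)|. \tag{2.4}$$
In particular, balls are convex bodies. By comparing volumes, a $t$-separated subset of a ball of radius $\Lambda t$ has at most $C\Lambda^{2d}$ points. So the balls $B(z,4t)$ centered on a $t$-net have bounded overlap.

Define the symmetric convex set
$$U(x,t)=\{u:|\dot\ell(u)|\le t\sqrt{\ell(x)+t^2}\ \text{for all }\ell\in\mathcal L\}\supset tF_x .$$
If $\rho(x,y)\le s$, then $|\dot\ell(y-x)|\le s(2\sqrt{\ell(x)}+s)$. Thus
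$$B(x,s)-x\subset(3s/t)\,U(x,t)\qquad(0<s\le t). \tag{2.5}$$
Conversely, for $t\le1$ and $x'=(1-t^2/2)x$,
$$x'+\tfrac\beta4U(x,t)\subset B(x,t),\qquad\text{and so}\qquad t^d|F_x|\le C|B(x,t)|. \tag{2.6}$$
To see this, note that $\ell(x')\ge\frac\beta2(\ell(x)+t^2)$. For $u\in\frac\beta4U(x,t)$ we get $|\dot\ell(u)|\le\ell(x')/2$ and $|\dot\ell(u)|\le\frac t4\sqrt{\ell(x')}$. Hence $x'+u\in K$ and $\rho(x',x'+u)\le t/4$. Also $\rho(x,x')\le t/\sqrt2$ by (2.3).

**Measures.** For a doubling measure $\mu$, put $V(x,t)=\mu(B(x,t))$ and $\nu=\log_2L$. Summing over dyadic annuli gives
$$\int_K(1+\rho(x,y)/t)^{-a}\,d\mu(y)\le C_aV(x,t)\qquad(a>\nu). \tag{2.7}$$

**Lemma 2.2.** For $q\in\Pi_{r-1}$, $0<t\le1$ and $x,z\in K$,
$$|q(x)|\le C(1+\rho(x,z)/t)^{2r}\,V(z,t)^{-1/p}\|q\|_{L^p(B(z,t),\mu)}.$$

*Proof.* Let $|q|$ attain its maximum over $B(z,t/2)$ at $y$. By (2.4) and Chebyshev's growth estimate on rays from $z$,
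$$|q(x)|\le C(1+\rho(x,z)/t)^{2r}|q(y)|.$$
In particular, $|q|\le C|q(y)|$ on $B(y,t)$.

On any convex body $B$ we have $\sup_B|\partial_uq|\le C\sup_B|q|$ for $u\in B-B$. This follows from John's theorem and the equivalence of norms on $\Pi_{r-1}$. By (2.6), $|\partial_uq|\le C|q(y)|$ on $B(y,t)$ for all $u\in U(y,t)$.

By (2.5), it follows that $|q|\ge|q(y)|/2$ on $B(y,ct)\subset B(z,t)$ for a small $c$. By doubling, this ball has measure comparable to $V(z,t)$. ∎

## 3. A polynomial partition of unity

**Proposition 3.1.** For each $n\ge0$ there are finitely many points $a_\alpha\in K$ and polynomials $\phi_\alpha\in\Pi_n$, nonnegative on $K$, such that $\sum_\alpha\phi_\alpha=1$ and
$$\sum_{\alpha:\ \rho(x,a_\alpha)>s}\phi_\alpha(x)\le Ce^{-c\sqrt{(n+1)s}}\qquad(x\in K,\ s>0). \tag{3.1}$$
The constants depend only on $d$.

The construction is a noisy search for $x$ whose transition probabilities are polynomials in $x$. Coarse tests have low degree, so they can be repeated many times. This allocation of repetitions is borrowed from robust phase estimation; see [12].

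*Proof.* **Step 1: a test.** Let $b\in K$, $0<s\le1$ and $k\in\mathbb N$. We construct a polynomial $\chi_b$ of degree at most $Ck/s$, with $0\le\chi_b\le1$ on $K$, such that
$$\chi_b\ge1-C4^{-k}\ \text{ on }B(b,s),\qquad \chi_b(x)\le4^{-k}\ \text{ if }3s<\rho(x,b)\le12s. \tag{3.2}$$

Cover this annulus by at most $C$ balls $B(b',s)$ with centers in it. For each $b'$ there is $\ell\in\mathcal L$ such that $\sqrt\ell$ maps $B(b,s)$ and $B(b',s)$ to sets at distance at least $s$.

Choose an even $(1/s)$-Lipschitz function $[-1,1]\to[\frac1{32},\frac{31}{32}]$ equal to $\frac{31}{32}$ on the first set and $\frac1{32}$ on the second. By Jackson's theorem, it is within $\frac1{32}$ of an even polynomial $G$ of degree at most $C/s$. Then $T=G(\sqrt\ell)$ is a polynomial with values in $[0,1]$ on $K$. It satisfies $T\ge\frac{15}{16}$ on $B(b,s)$ and $T\le\frac1{16}$ on $B(b',s)$.

The majority polynomial
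$$A_k(u)=\sum_{i=k}^{2k-1}\binom{2k-1}{i}u^i(1-u)^{2k-1-i}$$
satisfies $0\le A_k(u)\le(4u)^k$ and $A_k(1-u)=1-A_k(u)$ on $[0,1]$. Let $\chi_b$ be the product of the polynomials $A_k(T)$ over all $b'$. Then (3.2) holds.

**Step 2: one refinement.** Given $a\in K$, let $b_1,\dots,b_N$ be a maximal $s$-separated subset of $B(a,6s)$. Then $N\le C$. Put
$$\psi_{a,b_i}=\chi_{b_i}\prod_{j<i}(1-\chi_{b_j})\quad(i<N),\qquad \psi_{a,b_N}=\prod_{j<N}(1-\chi_{b_j}).$$
These polynomials are nonnegative on $K$, sum to $1$, and have degree at most $Ck/s$. Moreover,
$$\sum_{i:\ \rho(x,b_i)>3s}\psi_{a,b_i}(x)\le C4^{-k}\qquad(x\in B(a,6s)). \tag{3.3}$$
Indeed, a term with $i<N$ is at most $\chi_{b_i}(x)\le4^{-k}$. If the term $i=N$ occurs, then $x\in B(b_j,s)$ for some $j<N$, and that term is at most $1-\chi_{b_j}(x)\le C4^{-k}$.

**Step 3: iteration.** Fix $m\ge1$. At level $i=1,\dots,m$, apply Step 2 with
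$$s_i=2^{-i},\qquad k_i=\lceil2^{(m-i)/2}\rceil,$$
and denote the resulting polynomials by $\psi^{(i)}$.

Consider all paths $\alpha=(a_0,\dots,a_m)$ in which $a_0=0$ and $a_i$ is one of the points attached to $a_{i-1}$ at level $i$. Set
$$a_\alpha=a_m,\qquad\phi_\alpha=\prod_{i=1}^m\psi^{(i)}_{a_{i-1},a_i}.$$
Then $\phi_\alpha\ge0$ on $K$ and $\sum_\alpha\phi_\alpha=1$. Also
$$\deg\phi_\alpha\le C\sum_{i\le m}2^i2^{(m-i)/2}\le C_02^m.$$

Fix $x\in K$ and regard $\phi_\alpha(x)$ as the probability of the path $\alpha$. Say that level $j$ fails if $\rho(x,a_j)>3s_j$. Level $0$ does not fail. Since $3s_{j-1}=6s_j$, (3.3) shows that the first failure occurs at level $j$ with probability at most $C4^{-k_j}$.

If level $i$ does not fail, then $\rho(x,a_m)\le3s_i+\sum_{j>i}6s_j\le9s_i$. Therefore
$$\sum_{\rho(x,a_\alpha)>9\cdot2^{-i}}\phi_\alpha(x)\le C\sum_{j\le i}4^{-k_j}\le C\exp(-2^{(m-i)/2})\qquad(1\le i\le m).$$

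If $n<2C_0$, use the single polynomial $1$. Otherwise take the largest $m$ with $C_02^m\le n$. For $9\cdot2^{-m}\le s\le1$, choosing $i$ with $s/2<9\cdot2^{-i}\le s$ gives (3.1). For all other $s$, (3.1) is trivial. ∎

Choose $A=A(d)$ large, and for $n\ge1$ put
$$Q_x=\sum_{\rho(x,a_\alpha)\le A/n}\phi_\alpha\in\Pi_n.$$
By (3.1), for every $M>0$ and $y\in K$,
$$Q_x(x)\ge\tfrac23,\qquad 0\le Q_x(y)\le\min\{1,\ C_M(1+n\rho(x,y))^{-M}\}. \tag{3.4}$$

If $x_1,\dots,x_N$ are $(2A/n)$-separated, then $\sum_iQ_{x_i}\le1$ on $K$. The matrix $(Q_{x_i}(x_j))$ is therefore strictly diagonally dominant, so $N\le\dim\Pi_n$. This recovers the packing bound of [5] by the same dimension count:
$$\text{an $\epsilon$-separated subset of $K$ has at most $C\epsilon^{-d}$ points}\qquad(0<\epsilon\le1). \tag{3.5}$$

## 4. Local Bernstein inequalities

The next lemma is a complex form of the inscribed ellipse method; compare [14] and [1].

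**Lemma 4.1.** If $P\in\Pi_m$, $x\in K$, $u\in U(x,t)$ and $\zeta\in\mathbb C$ with $|\zeta|\le1$, then
$$|P(x+\zeta u)|\le e^{Cmt}\|P\|_\infty.$$

*Proof.* Define $\sigma>0$ by $S:=\sinh\frac\sigma2=t\sqrt{2/\beta}$, and let $H=\cosh\frac\sigma2$. Put
$$y=\frac{x+(\operatorname{Re}\zeta)u}{H^2},\qquad v=\frac{(\operatorname{Im}\zeta)u}{2SH}.$$
Then $\gamma_{y,v}(i\sigma)=x+\zeta u$. Since $|\dot\ell(u)|\le\ell(x)/2+t^2$, we have
$$H^2\ell(y)=\ell(x)+(\operatorname{Re}\zeta)\dot\ell(u)+S^2\ell(0)\ge\tfrac12(\ell(x)+t^2).$$
Also $H^2\dot\ell(v)^2\le\frac\beta8(\ell(x)+t^2)$. Thus $y\in K$, and $v\in F_y$ by (2.1).

The trigonometric polynomial $P\circ\gamma_{y,v}$ has degree at most $m$ and is bounded by $\|P\|_\infty$ on $\mathbb R$. Its modulus at $i\sigma$ is therefore at most $e^{m\sigma}\|P\|_\infty$. Finally, $\sigma\le2S$. ∎

For $P\in\Pi_n$, $n\ge1$ and $M>0$, we use a Peetre-type maximal function, as Dai [2] did on the sphere:
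$$P^*(x)=\max_{y\in K}|P(y)|(1+n\rho(x,y))^{-M}.$$
The triangle inequality gives $P^*(y)\le(1+n\rho(x,y))^MP^*(x)$.

**Lemma 4.2.** Let $T_xP$ be the Taylor polynomial of $P$ of degree $r-1$ at $x$. With constants that may also depend on $M$,
$$\mathcal D^rP(x)\le Cn^rP^*(x), \tag{4.1}$$
$$|P(y)-T_xP(y)|\le C(n\rho(x,y))^rP^*(x)\qquad\text{if }n\rho(x,y)\le c, \tag{4.2}$$
$$\|P^*\|_{L^p(\mu)}\le C\|P\|_{L^p(\mu)}\qquad\text{if }Mp>\nu. \tag{4.3}$$

*Proof.* Let $u\in U(x,1/n)$. By (3.4), $\|PQ_x\|_\infty\le CP^*(x)$. For $|\zeta|\le1$, Lemma 4.1 gives
$$|(PQ_x)(x+\zeta u)|\le CP^*(x),\qquad|Q_x(x+\zeta u)|\le C.$$
By the Schwarz lemma, $|Q_x(x+\zeta u)|\ge\frac13$ for $|\zeta|\le c$. Hence $|P(x+\zeta u)|\le CP^*(x)$ on that disc.

Cauchy's estimates give (4.1), because $F_x/n\subset U(x,1/n)$. They also give (4.2), because $y-x\in3n\rho(x,y)\,U(x,1/n)$ by (2.5).

Estimate (4.3) is trivial for $p=\infty$. For $p<\infty$, let $y$ attain the maximum defining $P^*(x)$. Then $P^*(y)\le|P(y)|$. By (4.2) with $r=1$, we have $|P|\ge|P(y)|/2$ on $B(y,c/n)$ for a small $c$. Averaging over this ball and using doubling gives
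$$P^*(x)^p\le C\int_K\frac{|P(z)|^p\,d\mu(z)}{V(z,1/n)\,(1+n\rho(x,z))^{Mp}}.$$
Integrate in $x$ and apply (2.7). ∎

From now on, $M$ is a fixed positive integer with $Mp>\nu$.

**Proof of Theorem 3(a), (b).** Part (a) follows from (4.1) and (4.3).

For (b), take a small $\eta>0$ and partition $K$ by nearest points of an $(\eta/n)$-net. By (3.5) there are at most $C(n/\eta)^d$ cells. By (4.2) with $r=1$, and (4.3),
$$\Big\|P-\sum_jP(x_j)\mathbf 1_{R_j}\Big\|_{L^p(\mu)}\le C\eta\|P\|_{L^p(\mu)}.$$
Taking $\eta$ small enough proves (b). ∎

## 5. From local to global approximation

**Proposition 5.1.** Let $0<\kappa\le1$, $n\ge r$ and $t=\kappa/n$. For each $f\in L^p(\mu)$ there is $P\in\Pi_n$ with
$$\|f-P\|_{L^p(\mu)}+n^{-r}\|\mathcal D^rP\|_{L^p(\mu)}\le C_\kappa\,\Omega_r(f,t)_{p,\mu}.$$

*Proof.* Let $X$ be the $t$-net, and let $q_z$ attain the minimum $e_z$. Write $\langle x,y\rangle=1+\rho(x,y)/t$, and put
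$$\eta_z=V(z,t)^{-1/p}e_z,\qquad\eta_z^*=\max_{w\in X}\eta_w\langle z,w\rangle^{-M}.$$
For $p<\infty$, bounded overlap and (2.7) give
$$\sum_zV(z,t)(\eta_z^*)^p\le\sum_w\eta_w^p\sum_zV(z,t)\langle z,w\rangle^{-Mp}\le C\sum_we_w^p. \tag{5.1}$$
For $p=\infty$, use $\eta_z^*\le\max_we_w$ instead.

Apply Proposition 3.1 with degree $n-r+1$, which is at least $n/r$. Assign each $a_\alpha$ to a nearest point $w\in X$, and let $\varphi_w$ be the sum of the corresponding $\phi_\alpha$. Then $\sum_w\varphi_w=1$, and (3.1) gives
$$\sum_w\varphi_w(x)\langle x,w\rangle^k\le C_{k,\kappa}\qquad(x\in K,\ k>0). \tag{5.2}$$
Define $P=\sum_w\varphi_wq_w\in\Pi_n$.

If $z,z'\in X$ and $\rho(z,z')\le3t$, then $B(z,t)\subset B(z,4t)\cap B(z',4t)$. Lemma 2.2 and doubling give
$$|q_z(x)-q_{z'}(x)|\le C\langle x,z\rangle^{2r}(\eta_z+\eta_{z'})\qquad(x\in K).$$

Now let $z,w\in X$ be arbitrary, and put $\Lambda=\langle z,w\rangle$. Divide the segment $[z,w]$ into $\lfloor\Lambda^2\rfloor$ equal parts, and replace each division point by a nearest point $z_i\in X$. By (2.3), $\rho(z_i,z_{i+1})\le3t$ and $\langle z,z_i\rangle\le2\Lambda$. Summing along this chain gives
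$$|q_w(x)-q_z(x)|\le C\Lambda^{M+2r+2}\langle x,z\rangle^{2r}\eta_z^*.$$
Since $\Lambda\le\langle x,z\rangle\langle x,w\rangle$, (5.2) yields
$$|P(x)-q_z(x)|\le C_\kappa\langle x,z\rangle^{M'}\eta_z^*\qquad(x\in K),$$
where $M'=M+4r+2$.

Apply (4.1) to $P-q_z$ with exponent $M'$. On $B(z,t)$ we obtain
$$|f-P|+n^{-r}\mathcal D^rP\le|f-q_z|+C_\kappa\eta_z^*.$$
These balls cover $K$, so (5.1) completes the proof. ∎

All three inverse theorems use the following standard argument.

**Lemma 5.2.** Fix $n\ge1$. Let $\Phi\ge0$ be a functional on $L^p(\mu)$ that vanishes on constants, with $\Phi^{\bar p}$ subadditive. Suppose that

1. $\Phi(f)\le C\|f\|_p$ for all $f$;
2. $\Phi(P)\le C(m/n)^r\|P\|_p$ for $P\in\Pi_m$ and $1\le m\le n$.

Then $\Phi(f)$ is bounded by the right side of (I).

*Proof.* Let $P_k$ be best approximants and let $2^j\le n<2^{j+1}$. Telescoping through $P_0,P_1,P_2,P_4,\dots,P_{2^j}$ gives
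$$\Phi(f)^{\bar p}\le CE_{2^j}(f)_p^{\bar p}+C\sum_{i=0}^j(2^i/n)^{r\bar p}E_{\lfloor2^{i-1}\rfloor}(f)_p^{\bar p}.$$
Now use the monotonicity of $E_k(f)_p$. ∎

**Proof of Theorem 3(c).** Proposition 5.1 gives (J).

For $P\in\Pi_m$ with $1\le m\le n$, form $P^*$ with $m$ in place of $n$. Then
$$\min_{q\in\Pi_{r-1}}\ \sup_{B(x,4/n)}|P-q|\le C(m/n)^rP^*(x). \tag{5.3}$$
This follows from (4.2) when $4m/n\le c$, and by taking $q=0$ otherwise.

Take $\Phi=\Omega_r(\cdot,1/n)_{p,\mu}$. Condition 1 of Lemma 5.2 follows from bounded overlap. Condition 2 follows from (5.3), bounded overlap and (4.3), since $P^*(z)\le CP^*(x)$ for $x\in B(z,4/n)$. ∎

## 6. Straight differences: proof of Theorem 2

From now on $\mu$ is Lebesgue measure, which is doubling with $L=4^d$ by (2.4). On $K\times K$ put
$$d\pi_t(x,y)=|B(x,t)|^{-1}\mathbf 1_{\{\rho(x,y)\le t\}}\,dx\,dy.$$
For measurable $G\ge0$ and $0\le\lambda\le1$,
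$$\int G(x_\lambda)\,d\pi_t(x,y)\le8^d\int_KG. \tag{6.1}$$
To prove this, substitute $w=x_\lambda$ for whichever of $x,y$ has coefficient at least $\frac12$. The other variable lies in $B(w,t)$, and $|B(w,t)|\le4^d|B(x,t)|$.

**The inverse theorem.** For $\Phi=\tau_r(\cdot,1/n)_p$, (6.1) gives condition 1 of Lemma 5.2. Since $\delta^r$ annihilates $\Pi_{r-1}$ and balls are convex, (5.3) and (4.3) give condition 2.

**The direct theorem.** Dekel and Leviatan [7] proved that, for every convex body $B$ and $0<p\le\infty$,
$$\min_{q\in\Pi_{r-1}}\|f-q\|_{L^p(B)}\le C(d,r,p)\sup_{u\in\mathbb R^d}\|\delta^rf(\cdot,\cdot+u)\|_{L^p(B\cap(B-u))}.$$

For $p<\infty$ we replace the supremum by an average, using a standard double-difference identity. Fix $u$. For $x\in B\cap(B-u)$ and $w\in B$, put
$$x_{jk}=(1-\tfrac jr)x+\tfrac jr\big((1-\tfrac kr)(x+u)+\tfrac krw\big)\in B\qquad(0\le j,k\le r).$$
Sum $(-1)^{j+k}\binom rj\binom rkf(x_{jk})$ in the two possible orders. This gives
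$$\delta^rf(x,x+u)=\sum_{j=1}^r(-1)^j\binom rj\big[\delta^rf(x_{j0},x_{jr})-\delta^rf(x_{0j},x_{rj})\big].$$
Each pair of points on the right is an affine function of $(x,w)$ with Jacobian $(j/r)^d$. Take $p$th powers, integrate in $x$ and average in $w$. We obtain
$$\min_{q\in\Pi_{r-1}}\|f-q\|_{L^p(B)}^p\le\frac C{|B|}\int_B\int_B|\delta^rf(x,y)|^p\,dy\,dx.$$

Apply this to the balls $B=B(z,t/2)$ centered on a $(t/8)$-net. They have bounded overlap, and $B\subset B(x,t)\subset B(z,3t/2)$ for $x\in B$. Hence
$$\Omega_r(f,t/8)_p\le C\tau_r(f,t)_p.$$
For $p=\infty$ this follows directly from the Whitney inequality.

By Proposition 5.1, for $0<\kappa\le1$ and $n\ge r$ there is therefore $P\in\Pi_n$ with
$$\|f-P\|_p+n^{-r}\|\mathcal D^rP\|_p\le C_\kappa\,\tau_r(f,\kappa/n)_p. \tag{6.2}$$
In particular, (J) holds for $\tau_r$.

**The $K$-functional.** Take $n=\lceil1/t\rceil$. By (2.4), $\tau_r(f,1/n)_p\le C\tau_r(f,t)_p$. So (6.2) bounds the infimum in Theorem 2 by $C\tau_r(f,t)_p$.

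Conversely, let $\rho(x,y)\le t$, $0<\lambda<1$ and $\lambda_*=\min(\lambda,1-\lambda)$. Then
$$\dot\ell(y-x)^2\le2t^2(\ell(x)+\ell(y))\le2t^2\ell(x_\lambda)/\lambda_*. \tag{6.3}$$
Thus $y-x\in Ct\lambda_*^{-1/2}F_{x_\lambda}$.

For $g\in C^r$, the quantity $(-r)^r\delta^rg(x,y)$ is the expectation of $\partial_{y-x}^rg(x_\lambda)$, where $\lambda$ is the mean of $r$ independent uniform variables on $[0,1]$. The density of $\lambda$ is at most $C\lambda_*^{r-1}$. Therefore
$$|\delta^rg(x,y)|\le Ct^r\int_0^1\lambda_*^{r/2-1}\,\mathcal D^rg(x_\lambda)\,d\lambda.$$
For $p\ge1$, Minkowski's inequality and (6.1) give $\tau_r(g,t)_p\le Ct^r\|\mathcal D^rg\|_p$. Combining this with $\tau_r(f-g,t)_p\le C\|f-g\|_p$ completes the proof. ∎

## 7. Elliptic differences: proof of Theorem 1

The sets $F_x$ may degenerate irregularly near the boundary. The next lemma controls this on average.

**Lemma 7.1.** For $w\in K$ and $t>0$,
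$$\int_{B(w,t)}\frac{dx}{|F_x|}\le Ct^d.$$

*Proof.* The convex body $B=B(w,t)$ has its own Dubiner metric $\rho_B$. We first show that $\rho_B\ge\rho/(4t)$ on $B$.

For $\ell\in\mathcal L$, the range of $\sigma=\sqrt\ell$ on $B$ is an interval $[a,b]$ with $0<b-a\le2t$. The affine function $\tilde\ell=(\ell-a^2)/(b^2-a^2)$ has minimum $0$ and maximum $1$ on $B$. For $a<\sigma\le b$,
$$\frac{d\sqrt{\tilde\ell}}{d\sigma}=\frac{\sigma}{\sqrt{(\sigma^2-a^2)(b^2-a^2)}}\ge\frac b{b^2-a^2}\ge\frac1{4t}.$$
This proves the claim.

Apply (3.5) to the body $B$. For $\epsilon\le t$, it shows that $B$ is covered by at most $C(t/\epsilon)^d$ balls $B(z,\epsilon)$. By (2.4), the integral of $|B(x,\epsilon)|^{-1}$ over each of them is at most $4^d$. Hence
$$\int_B\frac{\epsilon^d}{|B(x,\epsilon)|}\,dx\le Ct^d.$$

If $x$ is interior to $K$ and $\epsilon^2\le\min_{\ell\in\mathcal L}\ell(x)$, then (2.1) and (2.5) give $B(x,\epsilon)-x\subset C\epsilon F_x$. Fatou's lemma, as $\epsilon\to0$, finishes the proof. ∎

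### The inverse theorem

We check the conditions of Lemma 5.2 for $\Phi=\omega_r(\cdot,1/n)_p$.

Let $0<\theta\le1$ and $G\ge0$. Substitute $w=\gamma_{x,v}(\theta)$ for $v$. By (2.2) and Lemma 7.1,
$$\int_K\frac1{|F_x|}\int_{F_x}G(\gamma_{x,v}(\theta))\,dv\,dx\le\int_K\frac{G(w)}{\sin^d\theta}\int_{B(w,\theta)}\frac{dx}{|F_x|}\,dw\le C\int_KG.$$
The case $\theta=0$ is trivial. So $\omega_r$ is well defined on $L^p(K)$, and condition 1 holds.

Next let $P\in\Pi_m$ with $1\le m\le n$, let $v\in F_x$, and put $T=P\circ\gamma_{x,v}$. By (2.2), $|T(\theta)|\le(1+m|\theta|)^MP^*(x)$ on $\mathbb R$. Thus the entire function
$$T(\theta)\Big(\frac{\sin(m\theta/2r)}{m\theta/2r}\Big)^M$$
has exponential type at most $Cm$ and is bounded by $CP^*(x)$ on $\mathbb R$.

It is therefore bounded by $CP^*(x)$ on the complex disc $|\theta|\le2r/m$, where the second factor is bounded away from zero. Cauchy's estimates give $|T^{(r)}|\le Cm^rP^*(x)$ on $[0,r/m]$. Hence
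$$|\Delta_h^rP(x,v)|\le C(m/n)^rP^*(x)\qquad(0<h\le1/n).$$
Now (4.3) gives condition 2, and (I) follows.

### The direct theorem

By (6.2), inequality (J) follows from the next proposition with $h=1/n$.

**Proposition 7.2.** Let $\kappa=\frac12\sqrt{\beta/r}$. For $0<h\le1/r$ and $0<p\le\infty$,
$$\tau_r(f,\kappa h)_p\le C\,\omega_r(f,h)_p.$$

*Proof.* **Step 1: an identity.** We eliminate terms by successive differencing, a classical device for linear functional equations.

For $1\le j\le r$ put $b_j=\frac12\cot(jh/2)$, so that $0<b_j\le1/h$. Since $b_j\sin(jh)=\cos^2(jh/2)$,
$$\gamma_{z+u,\,v-b_ju}(jh)=\gamma_{z,v}(jh)\qquad(z,u,v\in\mathbb R^d). \tag{7.1}$$
For $S\subset\{1,\dots,r\}$ let $b_S=\sum_{j\in S}b_j$. Whenever all the ellipses involved lie in $K$,
$$\delta^rf(z,z+ru)=\sum_S(-1)^{|S|}\,\Delta_h^rf(z+|S|u,\ v-b_Su). \tag{7.2}$$
To check this, expand each $\Delta_h^r$. For each $j\ge1$, the values at $\theta=jh$ cancel in pairs $S$, $S\cup\{j\}$, by (7.1). The values at $\theta=0$ sum to the left side.

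**Step 2: the ellipses lie in $K$.** Let $\rho(x,y)\le t:=\kappa h$. Put $u=(y-x)/(2r)$ and $z_i=x+iu$ for $0\le i\le2r$. The identity $(1-Z^2)^r=(1+Z)^r(1-Z)^r$ gives
$$\delta^rf(x,y)=\sum_{k=0}^r\binom rk\delta^rf(z_k,z_{k+r}).$$
Up to sign, the term $k=r$ is the term $k=0$ for the pair $(y,x)$. Interchanging $x$ and $y$ changes the density of $\pi_t$ by a factor of at most $4^d$. It therefore suffices to estimate the term with a fixed $k<r$.

For $0<i<2r$ we have
$$\ell(z_i)\ge\frac{\ell(x)+\ell(y)}{2r}\ge\frac{\ell(z_k)}{2r}.$$
With $a=1/\sqrt{8r}$, (2.1) then gives $aF_{z_k}\subset\frac12F_{z_i}$.

By (6.3), $\dot\ell(u)^2\le t^2\ell(z_i)/r$. Since $b_S\le r/h$,
$$\dot\ell(b_Su)^2\le r\kappa^2\ell(z_i)=\tfrac\beta4\ell(z_i),$$
so $b_Su\in\frac12F_{z_i}$.

If $S\ne\emptyset$, then $0<k+|S|<2r$. Consequently
$$v-b_Su\in F_{z_{k+|S|}}\qquad\text{for all }v\in aF_{z_k}. \tag{7.3}$$
This also holds, trivially, for $S=\emptyset$. Thus (7.2) applies with $z=z_k$. Taking $v=0$ proves the proposition for $p=\infty$.

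**Step 3: integration.** For $p<\infty$ put
$$g(w)=\frac1{|F_w|}\int_{F_w}|\Delta_h^rf(w,v)|^p\,dv,$$
so that $\int_Kg\le\omega_r(f,h)_p^p$. Take $p$th powers in (7.2) and average over $v\in aF_{z_k}$. By (7.3), for almost every pair $(x,y)$ with $\rho(x,y)\le t$,
$$|\delta^rf(z_k,z_{k+r})|^p\le C\sum_{i=k}^{k+r}\frac{|F_{z_i}|}{|F_{z_k}|}\,g(z_i).$$

Integrate against $\pi_t$. By (6.1), the term $i=k$ contributes at most $C\int_Kg$.

For $i>k$, change variables from $(x,y)$ to $(z,w)=(z_k,z_i)$. The Jacobian is $((i-k)/2r)^d$. Moreover, $z\in B(w,t)$ and $|B(x,t)|\ge4^{-d}|B(w,t)|$. By Lemma 7.1 and then (2.6), this term contributes at most
$$C\int_Kg(w)\frac{|F_w|}{|B(w,t)|}\int_{B(w,t)}\frac{dz}{|F_z|}\,dw\le C\int_Kg(w)\frac{t^d|F_w|}{|B(w,t)|}\,dw\le C\int_Kg.$$
This proves the proposition and completes the proof of Theorem 1. ∎
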